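# Levels of Pseudoplanes in 3D, and in Higher Dimensions Too

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *level* of a vertex in an arrangement of planes is the number of planes passing below it. In 2001, Sharir, Smorodinsky, and Tardos showed that, for $n$ planes in $\mathbb R^3$, each level has $O(n^{5/2})$ vertices. For pseudoplanes, only weaker bounds have been published.

We prove that every level in every simple arrangement of $n$ pseudoplanes has $O(n^{12/5+\varepsilon})$ vertices. Thus the exponent $5/2$ can be beaten for all abstract order types, realizable or not.

Moreover, the same argument gives $O(n^{d-d/(2d-1)+\varepsilon})$ for Euclidean arrangements of pseudohyperplanes in every dimension $d$.

## 1 Introduction

Levels in arrangements govern the cost of searching for a balanced partition of a point set. The Ham-Sandwich algorithm of Lo, Matoušek, and Steiger [12] walks along a level. The eight-partition algorithm of Aronov, Basit, Ramesh, Tasinato, and Wagner [1] walks along the intersection of two levels in $\mathbb R^3$. Those authors show that, without a separation hypothesis, such an intersection has worst-case complexity $\Theta(h_3(n))$, where $h_3(n)$ is the maximum number of halving planes of $n$ points [1, Fact 3.1].

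Bounding the size of a level is the $k$-set problem. The two classical results are the following.

**Theorem 1.1** ([8, 20]). *A level of $n$ lines or pseudolines has $O(n^{4/3})$ vertices.*

**Theorem 1.2** ([17]). *A level of $n$ planes in $\mathbb R^3$ has $O(n^{5/2})$ vertices.*

OpenAI [14] recently lowered the first exponent by an unspecified constant, for straight lines only. Tóth's lower bound for planes is $n^2e^{\Omega(\sqrt{\log n})}$ [21]. Theorem 1.2 has resisted extension to pseudoplanes: Sharir and Ziv [18] obtained $O(n^{8/3})$ for a class of them, and Chan [5] obtained $O(n^{2.997})$ for more general surfaces. For straight hyperplanes, Sharir [16] proved $O(n^{4-1/18})$ in $\mathbb R^4$. In higher dimensions, the published savings over the trivial exponent $d$ tend to zero; see [15].

Our first result applies to all pseudoplane arrangements in the sense of oriented matroid theory. As usual, the arrangement is assumed to have a cell below all of its members.

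**Theorem 1.3.** *For every $\varepsilon>0$, a level in a simple arrangement of $n$ pseudoplanes has $O(n^{12/5+\varepsilon})$ vertices.*

This includes straight planes, so it also bounds $h_3(n)$ and the intersection of two levels. It is the case $d=3$, $w=1$ of the next theorem. Put
$$\gamma_d=\frac{d}{2d-1}.$$

**Theorem 1.4.** *Consider a simple arrangement of $n$ pseudohyperplanes in dimension $d\ge2$ with a bottom cell. If $d\ge4$, assume that the arrangement induced on each member is Euclidean. Then any $w\le n$ consecutive levels have $O_{d,\varepsilon}(n^{d-\gamma_d+\varepsilon}w^{\gamma_d})$ vertices in total.*

Euclidean arrangements, defined in Section 2, include all straight ones. The exponents for $d=2,3,4$ are $4/3$, $12/5$, and $24/7$, and the saving exceeds $1/2$ in every dimension.

Roughly speaking, a worst possible arrangement is equally bad at all scales, and a typical hyperplane follows the level through many cells. A family of hyperplanes that rarely meet inside a cell can be used to sweep that cell. We show that Lovász's lemma [13] holds for such sweeps. It forces the whole family to visit hardly more subcells than one hyperplane can. We group the hyperplanes into few such families and follow them to finer scales, until they occupy fewer cells than the level needs.

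Several ingredients are borrowed. The sampling identity in Lemma 2.7 is Clarkson's [6]; see also Welzl [22]. Controlling such counts through Leray complexes goes back to Kalai [11]. We use random sampling as in Clarkson and Shor [7], and adapt the zone arguments of [2, 19]. Counting at a coarse scale to make the problem self-similar has a counterpart in [14].

We do not know whether the Euclidean hypothesis can be dropped for $d\ge4$, or what the true exponent for pseudoplanes is.

## 2 The topological tools

### 2.1 Notation and preliminaries

We use the topological model of oriented matroids [4, Chapter 5]. An *arrangement* is a finite family of centrally symmetric PL $(d-1)$-spheres in $\mathbb S^d$, any $d+1$ of which can be carried to the coordinate great spheres by a homeomorphism. In particular, all our arrangements are simple. We call the members *hyperplanes*, their intersections *flats*, and the one-dimensional flats *lines*.

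Each hyperplane $h$ has an open *upper* side $h^+$ and an open *lower* side $h^-$. The *level* of a point with respect to a set $H$ of hyperplanes is the number of $h\in H$ that have the point in $h^+$. A *bottom cell* is a cell of level $0$. Cells are closed. A *polytope* is a cell of a subfamily with more than $d$ members, and a *region* is a nonempty intersection of one or more open sides.

We use the following standard properties freely [4, Chapters 4 and 5].

- An intersection of sides with a flat of positive dimension is connected if it has interior points in that flat.
- An intersection of open sides with a polytope is empty or contractible.
- A cell is the intersection of the closed sides of its facets.
- Any two cells are joined by a path that crosses only the hyperplanes separating them, once each.

Let $f,g$ be two hyperplanes, with any choice of upper sides. Every line contained in neither of them meets the *wedge* $f^+\cap g^-$ in one arc, which we direct from $f$ to $g$. The arrangement is *Euclidean* if no wedge contains a directed cycle of edges. Straight arrangements and two-dimensional arrangements are Euclidean, and the property passes to subfamilies and to flats [4, Section 10.5].

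The next fact is the duality theorem of oriented matroid programming. It holds whether or not there are cycles.

**Fact 2.1** ([4, Sections 10.1–10.2]). *Let $\Pi$ be a polytope, bounded by hyperplanes other than $f$ and $g$, that meets $f^+\cap g^-$. If $\Pi\subset g^-$, exactly one vertex of $\Pi$ in the wedge is a sink of $\Pi$. If $\Pi$ meets $f^+\cap g^+$, none is.*

The following three lemmas are proved in Appendix A. For the first, let $P$ be a polytope cut out by members of $H$, and choose a generic point in the relative interior of each face. For a complete flag $\tau$ of faces, let $H_\tau$ consist of those $h\in H$ that do not have all $d+1$ chosen points in one open side. Let $Q_\tau$ be the intersection of the open sides containing these points, over $h\in H\setminus H_\tau$.

**Lemma 2.2** (Flags). *The sets $Q_\tau$ cover $P$.*

**Lemma 2.3** (Zones). *Let $Z$ be a set of $L$ hyperplanes, and let $Q$ be a region defined by other hyperplanes. The cells of $Z$ that meet $\partial Q$ have $O(L^{d-1}\log^{2d}L)$ vertices in total.*

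**Lemma 2.4** (Sign vectors). *Given $n$ points in a polytope, the hyperplanes avoiding them induce $O(n^d)$ sign vectors on them.*

To induct on the dimension, we need a weaker condition than having a bottom cell. A *pit* of $H$ in a region $Q$ is a cell of $H$ that is contained in $Q$ and lies on the lower side of each of its facets. A pit of a subset of $H$ contains a pit of $H$: take a cell of minimum level inside it.

An *instance* $(H,Q)$ consists of a set $H$ and a region $Q$ defined by other hyperplanes, such that $H$ has no pit in $Q$. It has *type E* if the arrangement is Euclidean. It has *type B* if $H$ has a bottom cell and the arrangement induced on each hyperplane is Euclidean. Both types are preserved by passing to subsets of $H$.

Our goal is the following more general statement.

**Theorem 2.5.** *Let $d\ge1$ and $1\le w\le m$. In an instance of type E or B with $|H|\le m$, any $w$ consecutive levels have $O_{d,\varepsilon}(m^{d-\gamma_d+\varepsilon}w^{\gamma_d})$ vertices in $Q$.*

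To deduce Theorem 1.4, remove a hyperplane $g$ that bounds the bottom cell, and take $Q=g^+$ and $Q=g^-$. The new bottom cell meets $g$, and every pit would contain it, so both are instances of type B. Only $O(n^{d-1})$ vertices lie on $g$.

### 2.2 Sweeping a polytope

Fix a polytope $\Delta$ that misses at least two hyperplanes. A *chord* is the intersection of $\Delta$ with a line. A directed chord *descends through* $a$ if it starts in $a^+$ and ends in $a^-$.

**Lemma 2.6** (Sweeps). *Let $\lambda\ge0$ be an integer. Let $\sigma$ be a set of hyperplanes that cross one directed edge of $\Delta$ from their lower to their upper sides, each meeting at most $\lambda$ others in $\Delta$. We can designate at most $|\sigma|/(2\lambda+1)$ of them as* leaves, *and direct all chords not contained in leaves, so that:*

1. *Every polytope in $\Delta$ with no facet on a leaf has a unique sink and a unique source. The sink is above, and the source below, every leaf crossing the polytope.*
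2. *Each directed chord descends through at most $9\lambda$ members of $\sigma$.*
3. *If the arrangement is Euclidean, there is no directed cycle.*

*Proof.* List $\sigma$ as $a_1,a_2,\dots$ along the edge, and put $\mu=2\lambda+1$. If $a_i$ and $a_j$ meet in $\Delta$, their union in $\Delta$ is connected, so every member between them meets one of the two in $\Delta$. Hence they are disjoint in $\Delta$ when $j-i\ge\mu$. In that case the part of $\Delta$ on or above $a_j$ lies above $a_i$.

The leaves are $f_i=a_{i\mu}$, for $1\le i\le L=\lfloor|\sigma|/\mu\rfloor$. Add two hyperplanes $f_0,f_{L+1}$ missing $\Delta$, with sides chosen so that $\Delta\subset f_0^+\cap f_{L+1}^-$. Between $f_i$ and $f_{i+1}$, direct the chords as in the wedge $f_i^+\cap f_{i+1}^-$. These directions agree at the leaves, which all chords cross upward.

By Fact 2.1, a polytope has one sink in the highest slab that it meets and none in the other slabs. Sources are symmetric. This proves (1). A directed cycle cannot cross a leaf, so it lies in one wedge, which proves (3).

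Suppose that a chord descends through $a_i$ and $a_j$, with $j-i\ge3\mu$. Some leaf $a_l$ has $i+\mu\le l\le j-\mu$, and the chord descends through it too, which is impossible. Since $3\mu\le9\lambda$ for $\lambda\ge1$, and all members are leaves for $\lambda=0$, we obtain (2). ∎

Fix such a sweep. A vertex in the interior of $\Delta$, lying on no leaf, is *extreme* if the $d$ edges of its lower orthant all point toward it or all point away from it. Chords keep their direction through a vertex, so the same condition may be tested on the upper orthant.

**Lemma 2.7** (Lovász's lemma for sweeps). *Let $Z$ be a set of $m$ hyperplanes crossing $\Delta$, with no leaves among them and no pit in the interior of $\Delta$. Then each level of $Z$ has $O(m^{d-1})$ extreme vertices.*

*Proof.* Let $\mathcal K$ be the complex of subsets of $Z$ whose upper sides have a common point in $\operatorname{int}\Delta$. By the nerve theorem, the subcomplex induced on $S\subseteq Z$ is homotopy equivalent to $\operatorname{int}\Delta$ with the intersection of the closed lower sides of $S$ removed. That intersection is empty or connected. If it is nonempty, it is not compact, as there are no pits. By Alexander duality, the subcomplex has no reduced homology in dimensions $\ge d-1$.

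We now use three standard results; see [10]. By Hochster's formula, the Stanley–Reisner ideal of $\mathcal K$ over $\mathbb Q$ has regularity at most $d$. By Bayer–Stillman, its reverse lexicographic generic initial ideal is stable, has the same Hilbert series, and is generated in degrees at most $d$. By Eliahou–Kervaire, this series is
$$\sum_u \frac{p^{\deg u}}{(1-p)^{m-\max(u)+1}},$$
where $u$ ranges over the minimal generators and $\max(u)$ is the largest index of a variable in $u$.

Let $S$ contain each member of $Z$ independently with probability $p$. The Hilbert series also equals $\Pr[S\notin\mathcal K]/(1-p)^m$.

When $S\in\mathcal K$, the polytope cut from $\Delta$ by the upper sides of $S$ has a unique source. Call a vertex $v$ a *candidate* if it is the source for the set $B(v)$ of members of $Z$ through it. Then $v$ is the source for $S$ exactly when it is a candidate, $B(v)\subseteq S$, and $S$ avoids the $j(v)$ members of $Z$ strictly above $v$. With $y=1-p$, we obtain
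$$1=\sum_{v\text{ candidate}}p^{|B(v)|}y^{j(v)}+\sum_u p^{\deg u}y^{\max(u)-1}.$$

All exponents of $p$ are at most $d$. After division by $p^d$, every term is therefore a power series in $y$ with nonnegative coefficients. Comparing coefficients, at most $\binom{j+d-1}{d-1}$ interior candidates have $j(v)=j$. These candidates are the extreme vertices of one kind. Reversing all directions handles the other kind. ∎

The last tool produces extreme vertices.

**Lemma 2.8** (Pits on a hyperplane). *Let $(H,Q)$ be an instance of type E or B, with $\Delta\subset Q$ and $a\in\sigma\subseteq H$. Let $U\subseteq H$ contain neither $a$ nor a leaf. Suppose that the arrangement induced by $U$ on $a$ has a pit $\Phi$ in $a\cap\operatorname{int}\Delta$, and that no chord descends through $a$ at a vertex of $\Phi$. Let $P\supset\Phi$ be the polytope cut from $\Delta$ by $U$.*

*Then $\Phi$ separates the source of $P$ from its sink, and some vertex of $P$ is extreme or lies on $\partial\Delta$.*

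*Proof.* Call a member of $U$ crossing $\Delta$ a *ceiling* if $P$ is on its lower side, and a *floor* otherwise. Let $\Pi\supseteq P$ be cut from $\Delta$ by the ceilings alone. Since $\Phi$ is a pit, $\Pi\cap a=P\cap a=\Phi$, and no floor meets $\Phi$.

The sinks of $P$ and $\Pi$ are above $a$. If $a$ is a leaf, this is Lemma 2.6(1). Otherwise, consider the sink of the part on or above $a$. It cannot lie on $a$, since no edge descends through $a$, so it is the sink of the whole polytope. Similarly, both sources are below $a$.

If the sink of $\Pi$ lies in $P$, it is extreme or on $\partial\Delta$, and we are done. Otherwise it lies below some floor $s$.

In type B this cannot happen. Intersect the lower sides of $s$ and of the hyperplanes bounding $\Phi$. This connected set contains the sink and the interior of the bottom cell, so it meets $a$. But it can do so only in $\Phi\cap s^-$, which is empty.

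In type E, consider the nonempty polytopes $\Pi\cap\overline{s^-}$, for floors $s$. Each misses $a$, and at least one is above $a$. Among the vertices of the arrangement in those above $a$, choose one, $v$, that cannot be reached from another by a directed path. Then $v$ is the source of each of these polytopes that contains it.

The vertex $v$ is not strictly below any floor, since it would then be the source of $\Pi$, which is below $a$. Hence $v\in P$. Being the source of $\Pi\cap\overline{s^-}$ for some $s$, it is extreme or on $\partial\Delta$. ∎

## 3 Levels in an extremal arrangement

We prove Theorem 2.5 by induction on $d$. For $d=1$, the region is an arc along which the level never falls and later rises, so each level has at most two vertices. From here on, $d\ge2$, $\gamma=\gamma_d$, and one of the two types is fixed.

Let $T(m,w)$ be the maximum that we want to bound. Let $\alpha\le d$ be the least number such that
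$$T(m,w)=O_\varepsilon\big(m^\varepsilon w^d(m/w)^\alpha\big)\quad\text{for all }\varepsilon>0.$$
Suppose, for a contradiction, that $\alpha>d-\gamma$. Fix $\delta$ and $b$ with
$$0<\delta<\min\Big\{\alpha-d+\gamma,\ \frac1{4d-2}\Big\},\qquad b=d-1-\gamma+\delta<\alpha-1.$$

For each $\eta>0$, there are $\varepsilon>0$ and arbitrarily large $m$ with $T(m,w)>m^\varepsilon w^d(m/w)^{\alpha-\eta}$ for some $w$. Since $T(m,w)\le m^d$, these pairs satisfy $m/w\ge m^{\varepsilon/d}$.

Letting $\eta\to0$ slowly, we obtain a sequence of instances $(H,Q)$ with $|H|=m$ and $R=m/w\to\infty$, and sets $V$ of vertices in $Q$ with levels in $[k,k+w)$, such that
$$\log m\lesssim1,\qquad |V|\gtrsim w^dR^\alpha,\qquad T(m',w')\lesssim w'^d(m'/w')^\alpha\quad(w'\le m'\le m).$$
Here $A\lesssim B$ means $A\le R^{o(1)}B$.

A *$p$-sample* contains each member of $H$ independently with probability $p$. For points $u,v$, let $B(u,v)$ be the set of $h\in H$ that have $u$, but not $v$, in $h^+$. A $p$-sample $S$ is *fair* if
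$$\big||S\cap B|-p|B|\big|=O\big(\log m+\sqrt{p|B|\log m}\big)$$
for $B=H$ and for all $B=B(u,v)$. There are $m^{O(1)}$ such sets, so Chernoff's bound gives fairness with probability $1-o(1)$.

In a cell of a fair $(1/M)$-sample, any two points have $|B(u,v)|=O(M\log m)$. Hence $|H_\tau|\lesssim M$ for each flag $\tau$. If the cell has $\lesssim1$ vertices, it is met by $\lesssim M$ hyperplanes, and by $\lesssim pM$ members of any fair $p$-sample with $p\ge1/M$.

Call a point *$M$-close* if its level is within $M\log^2m$ of $k$. For $M\ge w$, every point of a cell as above is $M$-close if the cell contains a vertex of $V$.

**Lemma 3.1** (Structure). *Fix an integer $\ell$. Along a subsequence there are $\rho=R^{\Omega(1)}$, a number $N$, and nested fair $(1/m_i)$-samples $S_0\subseteq\dots\subseteq S_\ell$, where $m_i=m_0\rho^{-i}\ge1$. There is also a forest whose* nodes of scale $i$ *are pairs $(a,\Delta)$, with $\Delta$ a cell of $S_i$ and $a\in H\setminus S_\ell$ crossing $\Delta$. The children of $(a,\Delta)$ have the form $(a,\Delta')$ with $\Delta'\subseteq\Delta$. The following hold.*

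1. *The cell of a node of scale $i$ lies in $Q$, has $\lesssim1$ vertices, consists of $m_i$-close points, and misses at least two hyperplanes.*
2. *All nodes of scale $i<\ell$ have the same number of children, which is at least $\rho^b$.*
3. *The nodes of scale $0$ use $\lesssim N$ cells. Any constant fraction of the nodes of scale $i$ uses $\gtrsim N\rho^{\alpha i}$ cells.*
4. *For a node $(a,\Delta)$ of scale $i\le\ell-3$, a fresh $(\rho^2/m_i)$-sample induces a pit in $a\cap\operatorname{int}\Delta$ with probability $1-o(1)$.*

*Proof.* Let $J$ be a large power of $\ell$, let $r=R^{1/(J+2)}$, and put $M_j=m/r^j$. Take nested $(1/M_j)$-samples, for $1\le j\le J+1$. Mark one of the $d$ hyperplanes through each vertex of $V$.

**Step 1: Cells with few vertices.** Inside $Q_\tau$, levels with respect to $H$ and to $H_\tau$ differ by a constant. Apply the bound on $T$ to each $(H_\tau,Q)$. By Lemma 2.2,
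$$\text{cells of the $j$-th sample with $n$ vertices in total contain }\lesssim n\,r^{-\alpha j}|V|\text{ vertices of }V.\tag{1}$$

Conversely, consider a $(1/M)$-sample with $w\le M\le m/\log^2m$. Its expected number of $M$-close vertices in $Q$ is $\lesssim M^{-d}M^d(m/M)^\alpha$. Its cells meeting $\partial Q$ have $\lesssim(m/M)^{d-1}$ vertices, by Lemma 2.3. Since $\alpha>d-1$, with probability $1-o(1)$,
$$\text{the cells containing vertices of $V$ have }\lesssim(m/M)^\alpha\text{ vertices in total.}\tag{2}$$

Discard the vertices of $V$ that lie on sampled hyperplanes, or in sample cells meeting $\partial Q$. By (1), these are a fraction $o(1)$.

Next, let $L=R^{o(1)}$, and thin the $j$-th sample to a $(1/(LM_j))$-sample. By (2), its cells containing vertices of $V$ have $\lesssim(r^j/L)^\alpha$ flags. For each such flag $\tau$, the set $Z_\tau$ of members of the $j$-th sample in $H_\tau$ has size at most $L'=L\log^2m$.

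Let $P$ be a cell of the $j$-th sample that contains a vertex of $V$ and has more than $L'$ facets. Each vertex $u$ of $P$ lies in some $Q_\tau$, and is a vertex of the cell of $Z_\tau$ containing $P$. That cell meets $\partial Q_\tau$, since otherwise it would equal $P$ and have at most $L'$ facets. By Lemma 2.3, all such cells $P$ have $\lesssim(r^j/L)^\alpha L^{d-1}$ vertices in total.

The hidden factors do not depend on $L$, so we can let $L$ grow fast enough to dominate them. By (1), we may then discard the vertices of $V$ in these cells too. Every remaining cell has $\lesssim1$ vertices.

For $v\in V$, its *node* at index $j$ is the pair formed by its marked hyperplane and its cell in the $j$-th sample.

**Step 2: Rich nodes.** Fix $j<j'$ and write $\rho=r^{j'-j}$. Call a node $(a,\Delta)$ at index $j$ *$\rho$-rich* if $a\cap\operatorname{int}\Delta$ contains at least $\rho^{-\gamma}M_j^{d-1}$ vertices that are $M_{j'}$-close.

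Condition on the $j$-th sample, and suppose that the node is not rich. The expected number of these vertices whose other $d-1$ hyperplanes lie in the $j'$-th sample is at most $\rho^{d-1-\gamma}$. Discard the vertices of $V$ whose node exceeds this bound by a factor $\log m$. By Markov's inequality, they are an expected fraction $o(1)$.

If $(a,\Delta')$ is a descendant at index $j'$, then $a\cap\Delta'$ has either a vertex of the kind just counted or one of $\lesssim\rho^{d-2}$ vertices on $\partial\Delta$. Thus a remaining node that is not rich has $\lesssim\rho^{d-1-\gamma}$ descendants at index $j'$. Do this for all $j<j'$, and fix fair samples for which all the discards amount to a fraction $o(1)$ of $V$.

Now suppose that $(a,\Delta)$ is rich and $\rho^3\le M_j$. Let $U$ be a fresh $(\rho^2/M_j)$-sample. Let $X$ count the $M_{j'}$-close vertices in $a\cap\operatorname{int}\Delta$ whose other hyperplanes lie in $U$. Then
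$$\mathbb EX\ge\rho^{2d-2-\gamma},\qquad \operatorname{Var}X\lesssim\rho^{2d-4}\,\mathbb EX.$$
So, with probability $1-o(1)$, the sample is fair, omits $a$, and has $X\ge\mathbb EX/2$.

In that event $\lesssim\rho^2$ members of $U$ cross $\Delta$. By fairness, the counted vertices lie in $\lesssim\rho$ consecutive levels of $U$. If $U$ induced no pit in $a\cap\operatorname{int}\Delta$, we would have an instance of type E in dimension $d-1$. Induction would give $X\lesssim\rho^{2d-2-\gamma_{d-1}}$, contradicting $\gamma_{d-1}>\gamma$. Hence rich nodes satisfy (4).

**Step 3: Choosing the scales.** Regard the vertices of $V$ as children of their nodes at index $J+1$. Working upward, keep the nodes whose number of children lies in the dyadic range that retains the most vertices. Trim these numbers to a common value. We retain $\gtrsim|V|$ vertices, and all nodes at one index now carry equally many of them.

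Let $r^{\beta_j}$ be the number of children at index $j\le J$, so $0\le\beta_j\le d+1$. There are $\lesssim r^dm$ nodes at index $1$, and $\gtrsim|V|/(wr)^{d-1}$ at index $J+1$. Therefore the mean of the $\beta_j$ is at least $\alpha-1-O(1/J)$.

Write $J=\ell^s$. Let $\mu_q$ be the largest mean over the $\ell^q$ equal consecutive blocks of indices. Since $\mu_0\le\dots\le\mu_s\le d+1$, some $q$ has $\mu_{q+1}-\mu_q\le(d+1)/s$. In a block attaining $\mu_q$, each of the $\ell$ subblocks has mean at least $\mu_q-\ell(d+1)/s$. For large $s$, this exceeds $b$.

Use the boundaries of these subblocks as the scales. If they are $j_0,j_0+g,\dots,j_0+\ell g$, put $\rho=r^g$ and $N=r^{\alpha j_0}$. Parts (1) and (2) are clear, and part (3) follows from equations (1) and (2). Since $b>d-1-\gamma$, every node of scale less than $\ell$ is rich, which gives (4). ∎

## 4 The main argument

Let $n_i$ be the number of nodes of scale $i$. A *piece* is a pair $(\Delta,\sigma)$ such that $(a,\Delta)$ is a node for each $a\in\sigma$. Its *weight* is the square root of the number of pairs in $\sigma$ that meet in $\Delta$.

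We first group many nodes into few pieces of small weight.

**Lemma 4.1** (Forming pieces). *For every small $\eta>0$ there is a constant $t$ with the following property. For each constant $A>0$, at least a third of the nodes of scale $1$ can be partitioned into $\lesssim N\rho^{dt+(d-1+\eta)A}$ pieces, of total weight $\lesssim n_1\rho^{-(1-\eta)A/2}$.*

*Proof.* Put $\theta=\eta/(4d)$. Let $x$ be a sufficiently large integer constant, and put $t=x^2$.

**Step 1: Groups.** Fix a node $(a,\Delta)$ of scale $0$. Another unsampled hyperplane $a'$ meets $a$ in $\lesssim\rho^{d-2}$ of its children's cells. This is a fraction $\lesssim\rho^{-1/3}$ of the children.

The set of these cells is determined by the signs of $a'$ at the $\lesssim\rho^d$ vertices of their sections by $a$. By Lemma 2.4, there are $\lesssim\rho^{d^2}$ such sets. So, with probability $1-o(1)$, a random $t$-tuple of children has the following property:

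$(*)$ every unsampled $a'\ne a$ meets $a$ in at most $3d^2$ of the $t$ cells.

Consequently, all but a fraction $o(1)$ of the children can be partitioned into tuples satisfying $(*)$. In each cell of a tuple, choose a directed edge that crosses $a$ upward.

A *group* consists of all hyperplanes that received a given tuple of cells $\Delta_1,\dots,\Delta_t$ and directed edges $e_1,\dots,e_t$. There are $\lesssim N\rho^{dt}$ groups. We treat each group $\sigma$ separately.

**Step 2: Clusters.** Starting from $\sigma$, we split clusters in $h$ rounds, where $x^{h-1}<\rho^A\le x^h$.

Given a cluster $C$, order it along each $e_q$ and cut it into *blocks* of $\lceil|C|/x\rceil$ consecutive members, the last possibly shorter. Put a test point on $e_q$ between every two consecutive blocks. There are at most $tx$ test points in all.

Choose $\lceil x^{1+\theta}\rceil$ test points at random, and classify the members of $C$ by their signs on them. By Lemma 2.4, there are $O(x^{d(1+\theta)})$ classes, and only $x^{O(1)}$ sign vectors on the whole set of test points. By a union bound, some choice ensures that members of one class differ on at most a fraction $x^{-1-\theta/2}$ of the test points. They then lie in different blocks for at most $tx^{-\theta/2}$ values of $q$.

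Split the classes into subclusters of size at most $\lceil|C|/x^d\rceil$, and choose a *center* in each. There are still $O(x^{d(1+\theta)})$ subclusters.

Call this round *good* for a pair $(a,q)$, with $a\in C$, if:

- $a$ meets at most $|C|/x$ other members of $C$ in $\Delta_q$;
- $a$ and its center lie in the same block of $e_q$; and
- this block contains at most $x^{d-1+(d+1)\theta}$ centers.

By $(*)$, the first condition fails for a fraction $O(1/x)$ of the pairs. The second fails for a fraction at most $x^{-\theta/2}$. The third fails in $O(x^{1-\theta})$ blocks, and never if the blocks are singletons, so it fails for a fraction $O(x^{-\theta})$. Hence at least half of the pairs $(a,q)$ have at most $\theta h$ bad rounds. Keep the corresponding nodes $(a,\Delta_q)$.

**Step 3: Colors.** Color each kept node by the following record. For a good round, note the index of its block modulo $3$ and the rank of its center among the centers in that block. For a bad round, note the index of its subcluster. The number of colors is at most
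$$2^h\big(3x^{d-1+(d+1)\theta}\big)^h\big(O(x^{2d})\big)^{\theta h}\le x^{(d-1+\eta)h}.$$
The pieces are the color classes, for each group and each $q$.

Suppose that two members of a piece meet in $\Delta_q$. We claim that they stay in one cluster throughout. This is immediate in a bad round. In a good round, every member of $C$ between them along $e_q$ meets one of the two in $\Delta_q$. So fewer than $2|C|/x$ members lie between them, and their block indices differ by at most $2$. They therefore share their block, and hence their center.

A final cluster has at most $\lceil|\sigma|x^{-dh}\rceil$ members. Thus the pieces for $\sigma$ and $q$ contain at most $|\sigma|^2x^{-dh}$ meeting pairs. By Cauchy–Schwarz, their total weight is at most $|\sigma|x^{-(1-\eta)h/2}$. Summing over groups and over $q$ completes the proof. ∎

Next, we show that a piece visits few subcells.

**Lemma 4.2** (Following a piece). *Let $G>2d$ and $i+G+dG+3\le\ell$. Let $(\Delta,\sigma)$ be a piece of scale $i$ and weight $y$. We can discard at most $2y$ of its nodes, and*
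$$\lesssim\big(y+|\sigma|\rho^{-dG}\big)\rho^{(d-1)(G+2)}$$
*descendants of the others at scale $i+G$, with the following effect. The remaining descendants at that scale form $\lesssim\rho^{(d-1)G+2d}$ pieces, of total weight $\lesssim y\rho^{(d-3/2)G+d}$.*

*Proof.* Put $\lambda=\lfloor y+|\sigma|\rho^{-dG}\rfloor$. Discard the at most $2y$ members that meet more than $\lambda$ others in $\Delta$. Divide the rest into $\lesssim1$ classes, according to a directed edge of $\Delta$ that crosses them upward.

Fix one class and its sweep from Lemma 2.6. It has at most $\rho^{dG}$ leaves. Write $m'=m_{i+G}\ge\rho^{dG+3}$ and $p=\rho^2/m'$.

Discard a descendant $(a,\Delta')$ if more than $p^{1-d}/4$ chords descend through $a$ in the interior of $\Delta'$. There are $\lesssim m_i^{d-1}$ chords, and each descends through at most $9\lambda$ members. So we discard $\lesssim\lambda(pm_i)^{d-1}=\lambda\rho^{(d-1)(G+2)}$ descendants, as allowed.

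Suppose that the remaining descendants use $K$ cells. Choose one descendant $(a,\Delta')$ for each cell, and take a fresh $p$-sample $U$. For each choice, the following all hold with probability at least $1/2$:

- $U$ is fair, and contains neither $a$ nor a leaf;
- $U$ induces a pit $\Phi$ in $a\cap\operatorname{int}\Delta'$; and
- no chord spanned by $U$ descends through $a$ in the interior of $\Delta'$.

Indeed, the first two fail with probability $o(1)$, using Lemma 3.1(4), and the third fails with probability at most $1/4$.

When they hold, Lemma 2.8 gives a polytope $P\supset\Phi$, cut from $\Delta$ by $U$, with a vertex that is extreme or on $\partial\Delta$. By fairness, the level of this vertex differs from $k$ by $\lesssim m'$.

We first count such vertices. Apply Lemma 2.7 to the hyperplanes crossing $\Delta$, other than the leaves. Omitting the leaves changes levels by at most $\rho^{dG}\le m'$. So $\lesssim m'm_i^{d-1}$ extreme vertices have levels in the relevant range. The expected number of them spanned by $U$ is
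$$\lesssim p^dm'm_i^{d-1}=\rho^{(d-1)G+2d}.$$
The expected number of vertices on $\partial\Delta$ is $\lesssim(pm_i)^{d-1}$, which is smaller. Each vertex belongs to at most $2^d$ polytopes $P$.

We next bound the number of cells $\Delta'$ that give the same $P$. By fairness, the source and sink of $P$ are separated by $\lesssim1/p\le m'$ hyperplanes, and hence by $\lesssim1$ members of $S_{i+G}$. So some path in $P$ from source to sink visits $\lesssim1$ cells of $S_{i+G}$. It must cross each of the pits $\Phi$, and these lie in the interiors of different cells. Hence $\lesssim1$ cells give the same $P$.

Taking expectations, $K\lesssim\rho^{(d-1)G+2d}$. The new pieces consist of the remaining descendants, grouped by class and by cell.

Finally, $\lesssim\rho^G$ members of $S_{i+G}$ cross $\Delta$. A pair meeting in $\Delta$ therefore meets in $\lesssim\rho^{(d-2)G}$ subcells. The new pieces have $\lesssim y^2\rho^{(d-2)G}$ meeting pairs in total, and Cauchy–Schwarz gives the bound on their weight. ∎

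*Proof of Theorem 2.5.* Choose a small $\eta\le\delta/2$, and let $t$ be as in Lemma 4.1. Let $G$ be a sufficiently large constant, and put
$$A=\frac{G^2}{2d-1},\qquad \ell=G^2+dG+4.$$
Form the pieces of Lemma 4.1. Then apply Lemma 4.2 to all current pieces, $G$ times in succession.

After $q\le G$ rounds we are at scale $i=1+qG$, where $n_i\ge\rho^{bqG}n_1$. Note that
$$d-\tfrac32-b=\frac1{4d-2}-\delta>0.$$
The total weight $Y$ of the pieces therefore satisfies
$$\frac{Y}{n_i}\lesssim\rho^{-(1-\eta)A/2+q((d-3/2-b)G+d)}\le\rho^{-\delta G^2/2+dG}.$$

By Lemma 3.1(2), the fraction of nodes lost in the next round is
$$\lesssim\big(Y/n_i+\rho^{-dG}\big)\rho^{(d-1)(G+2)}.$$
For large $G$, this is $o(1)$. So the final pieces contain at least a quarter of the nodes of scale $1+G^2$. By Lemma 3.1(3), there are $\gtrsim N\rho^{\alpha G^2}$ of these pieces.

On the other hand, $(d-1)(A+G^2)=(d-\gamma)G^2$. The number of final pieces is thus
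$$\lesssim N\rho^{dt+(d-1+\eta)A+G((d-1)G+2d)}\le N\rho^{(d-\gamma+\delta/2)G^2+2dG+dt}.$$
Since $\alpha>d-\gamma+\delta$, the two bounds contradict each other for large $G$. Hence $\alpha\le d-\gamma$. ∎

## A Flags, zones, and sign vectors

*Proof of Lemma 2.2.* Let $v$ lie in a face $F$ of positive dimension, with chosen point $o$. Consider the hyperplanes that have $o$ in an open side not containing $v$. Intersect their opposite closed sides with the flat of $F$.

The resulting set contains $v$ and a relative neighborhood of $-o$, so it is connected. As $-o\notin F$, it contains a point $v'$ on the boundary of $F$. Every open side containing both $o$ and $v'$ contains $v$.

Start with $F=P$, and repeat the argument with $v'$ in a facet of $F$, until a vertex is reached. This produces a flag $\tau$ with $v\in Q_\tau$. ∎

*Proof of Lemma 2.3.* The boundary of $Q$ is a sphere. It meets each flat of $Z$ in a sphere of one dimension less, or not at all. Inserting hyperplanes one at a time, the usual induction on the dimension shows that $Z$ cuts $\partial Q$ into $O(L^{d-1})$ parts. So $O(L^{d-1})$ cells meet $\partial Q$.

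Call a face *popular* if all cells containing it meet $\partial Q$. Let $c_i(Z)$ count the pairs $(u,F)$, with $F$ a popular $i$-face and $u$ a vertex of $F$. We must bound $c_d$.

A popular vertex gives a $d$-dimensional subcube among the sign vectors of the cells meeting $\partial Q$. Any set of $M$ vertices of a cube has a member with at most $\log_2M$ neighbors in the set. Removing such members repeatedly gives $c_0=O(L^{d-1}\log^dL)$.

Now let $i\ge1$ and $L>d+1$. Each pair $(u,F)$ survives the deletion of any of the $L-d$ hyperplanes not through $u$. Let $s$ be one of the $i$ hyperplanes bounding $F$ at $u$, and let $F'$ be the $i$-face across $s$ in the same flat.

If $F'$ is popular, so is $F\cap s$. This happens $O(c_{i-1})$ times. Otherwise, let $u'$ be the other end of the edge of $F'$ that leaves $s$ at $u$. Deleting $s$ then creates the new pair $(u',F\cup F')$. For a given $s$, each new pair arises at most $i$ times. Therefore
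$$\sum_{s\in Z}c_i(Z\setminus\{s\})\ge(L-d+1)\,c_i(Z)-O(c_{i-1}(Z)).$$

Take maxima over sets of size $L$, and divide by $L(L-1)\cdots(L-d+1)$. We find that $c_i(L)/\big(L(L-1)\cdots(L-d+2)\big)$ increases by $O(c_{i-1}(L)/L^d)$ from $L-1$ to $L$. By induction on $i$, we get $c_i=O(L^{d-1}\log^{d+i}L)$. ∎

*Proof of Lemma 2.4.* Take $d+2$ of the points. For each nonempty subset $X$ of them, intersect the polytope with all open sides containing $X$. These sets are contractible and increase with $X$. So there is a continuous map from the $(d+1)$-simplex to the polytope that sends each face $X$ into its set.

By the topological Radon theorem [3], two disjoint faces have intersecting images. No hyperplane separates their two vertex sets.

Now fix one of the $n$ points, and record for each hyperplane the set of points that it separates from this one. By the preceding paragraph, these sets shatter no $d+1$ points. Sauer's lemma [9] shows that there are $O(n^d)$ of them, and each corresponds to at most two sign vectors. ∎
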